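\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\A}{\mathcal A}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\I}{\mathcal I}
\newcommand{\OO}{\mathcal O}
\newcommand{\T}{\mathcal T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\alc}{\mathbf a}
\newcommand{\bb}{\mathfrak b}
\newcommand{\g}{\mathfrak g}
\newcommand{\ttt}{\mathfrak t}
\newcommand{\z}{\mathfrak z}
\newcommand{\ep}{\varepsilon}

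\begin{document}

\title[Versal deformations of special fibers of local models]{Versal deformations of special fibers of local models in the split, Iwahori case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The special fiber of a local model with Iwahori level structure is the admissible locus $\A(\mu)$, a union of Schubert varieties in an affine flag variety. We determine all flat deformations of $\A(\mu)$ as an abstract scheme, for every split group with simple root system, every cocharacter $\mu$, and every positive characteristic. The deformations are unobstructed, and the miniversal one is a Beilinson--Drinfeld family over a space of monic polynomials. The local models of the group and of its Weil restrictions, tame or wild, are arcs in this space. For minuscule $\mu$ it follows that the local model is the only flat proper lifting of $\A(\mu)$ which is regular in codimension $2$. No group action, embedding or generic fiber needs to be prescribed.
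\end{abstract}
\maketitle

\section{Introduction}

Local models are projective schemes over a $p$-adic ring of integers which have the same singularities as integral models of Shimura varieties with parahoric level structure. The linear-algebraic models of Rapoport and Zink \cite{RZ} need not be flat, and much work has gone into finding the right flat model and its special fiber. For split even orthogonal groups with Iwahori level, Smithling \cite{Sm} showed that the spin condition of Pappas and Rapoport gives a topologically flat model. His proof identifies each connected component of the reduced special fiber with an \emph{admissible locus}
\[
   \A(\mu)=\bigcup_{\nu\in W\mu}S_{t_\nu}
\]
in the affine flag variety. Flatness itself has since been proved by Yang, Zachos and Zhao \cite{YZZ}. For general groups, flat models whose special fibers are admissible loci are provided by \cite{Zhu14,PZ,Le,FHLR}.

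One would like to know what singles out these models. They can be characterized by their $v$-sheaves \cite{AGLR}, and the $v$-sheaves have recently been given a Tannakian description \cite{LRVW}. He, Pappas and Rapoport \cite[\S2]{HPR} conjectured a characterization within the category of schemes: a local model, with the action of the parahoric group scheme, should be determined by its generic and special fibers with their group actions.

In this paper we keep only the special fiber, as an abstract scheme, and we find \emph{all} of its flat liftings. Let $k$ be an algebraically closed field of characteristic $p>0$. Let $G$ be a split group with simple root system of rank $r$, and write the dominant cocharacter $\mu$ in terms of fundamental coweights as $\sum_j m_j\varpi_j$. Let $R$ be a complete noetherian local ring with residue field $k$, and let
\[
   f=(f_1,\dotsc,f_r),\qquad f_j\in R[u]\text{ monic},\qquad f_j\equiv u^{m_j}\bmod \mathfrak m_R .
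\]
To $f$ is attached a flat projective $R$-scheme $M_f$ with special fiber $\A(\mu)$; see \S\ref{ss:family}. It consists of modifications of the trivial torsor on the $u$-line, with Iwahori structure at $u=0$, which are bounded by $\varpi_j$ along $f_j=0$. The universal $f$ lives over a power series ring $R_\mu$ in $\sum_j m_j$ variables over the Witt ring of $k$.

\begin{thm*}[\ref{st:main}]
The universal family $M_f\to\Spec R_\mu$ is a miniversal deformation of $\A(\mu)$. In particular, every flat proper $R$-scheme with special fiber $\A(\mu)$ is isomorphic to $M_f$ for some $f$.
\end{thm*}

For $\mu=\varpi_j$ minuscule, the Iwahori local model of $G$ is the scheme $M_f$ with $f_j=u-\pi$, where $\pi$ is a uniformizer. For a totally ramified Weil restriction of $G$, with uniformizer $\pi$ and cocharacter $(\mu_\sigma)_\sigma$, it is the one with $f_j=\prod_\sigma(u-\sigma\pi)^{\langle\alpha_j,\mu_\sigma\rangle}$. Thus the local models for all such extensions, however wild, lie in the smooth deformation space of a single scheme over $k$, which depends only on $\sum_\sigma\mu_\sigma$.

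\begin{cor*}[\ref{st:dvr}]
Let $X$ be a flat proper scheme over a complete discrete valuation ring, with special fiber $\A(\mu)$. If the generic fiber of $X$ is smooth, then it is a form of a product of minuscule flag varieties. If $\mu$ is minuscule, then $X$ is isomorphic to the local model if and only if it is regular in codimension $2$.
\end{cor*}

In view of \cite{YZZ}, this applies to each of the two components of the spin local model of \cite{Sm}, and characterizes it without reference to any equations.

The proof of the theorem has three steps. We
\begin{enumerate}
\item show that every first-order deformation of $\A(\mu)$ embeds in the affine flag variety;
\item show that every embedded first-order deformation can be moved by the loop group to one which is stable under the Iwahori subgroup; and
\item identify the stable ones with the deformations $M_f$.
\end{enumerate}
The first step rests on the following vanishing theorem.

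\begin{thm*}[\ref{st:H2}, \ref{st:embed}]
For every root $\beta$ of $G$, the associated line bundle satisfies $H^2(\A(\mu),L_\beta)=0$. Consequently the tangent sheaf of the affine flag variety has no $H^1$ on $\A(\mu)$.
\end{thm*}

For the second step we use that the image of $\A(\mu)$ under each of the $r+1$ standard $\mathbb P^1$-fibrations is stable under an additional copy of $SL_2$. This forces a certain weight to be dominant for all the simple affine roots, and hence to vanish.

The main theorem resembles the theorem of Brieskorn and Slodowy \cite{Sl}, which realizes the versal deformation of a rational double point inside a simple Lie algebra. Without Iwahori structure, and over $\mathbb C$, the families $M_f$ appear in \cite{DFF}. Hilbert schemes of the related degenerations of projective space were studied by Cartwright and Sturmfels \cite{CS}. For a single Schubert variety in a finite-dimensional complex flag variety, the vanishing of the higher cohomology of the tangent bundle is due to Kannan \cite{Ka}. Our proof of vanishing uses a Frobenius splitting of the equicharacteristic local model. Splittings compatible with the special fiber were constructed in \cite{Zhu14,HR22}; we need one which is also compatible with the opposite Schubert divisors, as in the work of Kumar and Schwede \cite{KS}.

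We treat only Iwahori level, and only split groups and their Weil restrictions. Our results concern the projective scheme $\A(\mu)$, and we make no claim about deformations of its individual singularities.

The paper is organized as follows. In \S\ref{s:adm} we describe $\A(\mu)$ in codimension one and construct $M_f$. Steps (1), (2) and (3) are carried out in \S\ref{s:van}, \S\ref{s:emb} and \S\ref{s:main}, respectively.

\subsection*{Notation}
We take $G$ to be split reductive over $\ZZ$, with almost simple and simply connected derived group, and with center a torus. Every simple root system arises in this way. We fix a maximal torus and a Borel subgroup $T\subset B$, with Weyl group $W$ and simple roots $\alpha_1,\dotsc,\alpha_r$. We write $\z\subset\ttt\subset\g$ for the Lie algebras over $k$ of the center, of $T$ and of $G$. Our hypotheses imply that every coroot is nonzero in $\ttt$, and that there are $\varpi_j\in X_*(T)$ with $\langle\alpha_i,\varpi_j\rangle=\delta_{ij}$. We fix $\mu=\sum m_j\varpi_j\neq0$ with all $m_j\geq0$.

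Let $LG$ be the loop group over $k$ in the variable $u$, let $I$ be the Iwahori subgroup determined by $B$, and let $\Fl=LG/I$. Put $L\g=\g((u))$ and $\bb=\Lie I$. An affine root $a=\alpha+l$ has root vector $e_a=e_\alpha u^l$ and root subgroup $x\mapsto U_a(x)$. It is \emph{positive} if it is positive on the base alcove $\alc$, that is, if $U_a\subset I$. It is \emph{small} if $0<a<1$ on $\alc$. Each root is the linear part of a unique small affine root. The simple affine roots are $a_0,\dotsc,a_r$, with linear parts $\alpha_0,\dotsc,\alpha_r$, reflections $s_i$, minimal parahoric subgroups $P_i$, and projections $\pi_i\colon\Fl\to LG/P_i$. For $\nu\in X_*(T)$ we put $t_\nu=\nu(u)^{-1}$, so that $t_\nu\alc=\alc+\nu$. We identify elements of the Iwahori--Weyl group with points of $\Fl$.

\section{Admissible loci}\label{s:adm}

We put $\A=\A(\mu)$, with its reduced structure. Its irreducible components $S_{t_\nu}$, $\nu\in W\mu$, all have the same dimension $d$. An element $w$ is \emph{admissible} if it lies in $\A$. We denote by $\tau$ the admissible element of length zero.

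\subsection{Schubert varieties}\label{ss:schubert}
In this subsection we recall standard facts; see \cite{Fa,PR,Ma}, and \cite[Chs.~2--3]{BK} for the finite-dimensional case. Schubert varieties in $\Fl$ and in the partial affine flag varieties are normal, Cohen--Macaulay and compatibly Frobenius split. Their Bott--Samelson resolutions are rational. In particular, intersections of unions of Schubert varieties are reduced.

A line bundle $L_\lambda$ on a reduced component of $\Fl$ is determined by its degrees $\lambda=(\lambda_0,\dotsc,\lambda_r)$ on the fibers of the $\pi_i$. It is globally generated if $\lambda$ is \emph{dominant}, meaning that all $\lambda_i\geq0$, and it is ample if all $\lambda_i>0$. Let $\omega_0,\dotsc,\omega_r$ be the standard basis of $\ZZ^{r+1}$ and let $\rho=\sum\omega_i$. If $\I_w\subset\OO_{S_w}$ is the ideal of the complement of the open cell, then the dualizing sheaf of $S_w$ is
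\begin{equation}\label{disp:omega}
   \omega_{S_w}\cong\I_w\otimes L_{-\rho}.
\end{equation}
The analogous formula holds on Bott--Samelson varieties.

Let $Y$ be a connected, reduced, finite union of Schubert varieties. Then $\OO_Y$ has a filtration with graded pieces $\I_w$ for $w\in Y$. Moreover $R\pi_{i*}\OO_Y=\OO_{\pi_i(Y)}$, and $H^{>0}(Y,L_\lambda)=0$ for dominant $\lambda$.

\subsection{Nodes}\label{ss:nodes}
We call a pair $(a,\nu)$, with $a$ a positive affine root and $\nu\in W\mu$, a \emph{node} if $v:=s_at_\nu$ has length $d-1$. Every admissible element of length $d-1$ arises in this way. Let $\alpha$ be the linear part of $a$. Since $a$ is negative on $\alc+\nu$, the integer $m:=-\langle\alpha,\nu\rangle$ is positive. Put $\nu':=s_\alpha\nu$ and $a':=m-a$. For $z\in\alc$ we have
\begin{equation}\label{disp:v}
   vz=z+\nu'-a(z)\alpha^\vee,\qquad 0<a(z)<m.
\end{equation}
It follows that $v=s_{a'}t_{\nu'}$, so $(a',\nu')$ is also a node. If $v$ lies below $t_{\nu''}$ with $\nu''\in W\mu$, then comparing linear parts gives $\nu''\in\nu+\ZZ\alpha^\vee$. Hence $\nu''\in\{\nu,\nu'\}$. Thus $v$ lies on exactly two components of $\A$, an observation due to Haines; see \cite{GL}.

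Let $C$ and $C'$ be the closures of $U_at_\nu$ and $U_{a'}t_{\nu'}$. Both contain $v$; indeed
\[
   U_a(x)t_\nu=U_{-a}(x^{-1})v,
\]
and likewise for $a'$. Let $K$ be the formal subgroup of $LG$ built from the negative part of $LT$ and the root subgroups $U_b$ with $b$ negative on both $\alc$ and $v\alc$. The completion of $\Fl$ at $v$ is the product of the completion of the cell $Iv$ with the slice $Kv\cong K$, compatibly with $I$-stable subschemes. The two components of $\A$ through $v$ are normal, hence smooth at $v$. So $\A$ meets the slice in $C\cup C'$, and $\A$ has an ordinary double crossing along $Iv$. The curves $C$ and $C'$ have tangent directions $e_{-a}$ and $e_{-a'}=e_au^{-m}$ at $v$.

Plainly $(a_i,\nu)$ is a node whenever $\langle\alpha_i,\nu\rangle<0$. The edges of the convex hull of $W\mu$ give further nodes.

\begin{lem}\label{st:edge}
Let $w\in W$ and $1\leq j\leq r$. Put $\nu=w\mu$, and let $a$ be the small affine root with linear part $\alpha=-w\alpha_j$. Then either $\langle\alpha,\nu\rangle=0$, or $(a,\nu)$ is a node with $\nu'=ws_j\mu$.
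\end{lem}

\begin{proof}
Suppose that $m_j>0$, so that $v=s_at_\nu<t_\nu$. Let $\Psi$ be the image under $ws_j$ of the set of positive roots. Then $\alpha$ is simple for $\Psi$ and $\nu'$ is dominant for $\Psi$. For $z\in\alc$ we have $vz=s_az+\nu'$, and therefore
\[
   \ell(v)\geq\sum_{\beta\in\Psi}\bigl(\lfloor\beta(vz)\rfloor-\lfloor\beta(z)\rfloor\bigr)
   =d+\sum_{\beta\in\Psi}\bigl(\lfloor\beta(s_az)\rfloor-\lfloor\beta(z)\rfloor\bigr).
\]
Without the floors, the last sum would be $-2a(z)$. Since $s_\alpha$ permutes $\Psi\smallsetminus\{\alpha\}$, the corresponding sum of fractional parts is $1-2a(z)$. Hence $\ell(v)\geq d-1$.
\end{proof}

In particular, any two components of $\A$ are linked by a chain of nodes.

\subsection{The schemes \texorpdfstring{$M_f$}{Mf}}\label{ss:family}
Let $\mathcal G$ be the dilatation of $G\times\mathbb A^1$ along $B\times\{0\}$. For $f$ as in the introduction, let $\Gr_f$ be the ind-projective ind-scheme of $\mathcal G$-torsors on $\mathbb A^1$ trivialized away from $\prod f_j=0$. It carries the usual action of the positive loop group along this divisor. If $R$ is artinian, then $\Gr_f$ is the affine flag variety over $R$. A geometric fiber of $\Gr_f$ is a product indexed by the roots $z$ of $\prod f_j$. The factor at $z$ is the affine Grassmannian if $z\neq0$, and the affine flag variety if $z=0$.

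Let $\mathcal L$ be the determinant line bundle on $\Gr_f$ attached to the adjoint representation. On $\Fl$ it is $L_{2\rho}$, and on the affine Grassmannian it has central charge $2h^\vee$ \cite[\S4]{Zhu14}. For dominant $\lambda\in X_*(T)$, let $\Gr_{\leq\lambda}$ be the closure of the $L^+G$-orbit of $t_\lambda$ in the affine Grassmannian. Its Hilbert polynomial $Q_\lambda$ with respect to $\mathcal L$ does not depend on the ground field. We shall use the identities
\begin{equation}\label{disp:hilb}
   \chi(\A(\lambda),\mathcal L^n)=Q_\lambda(n)
   \qquad\text{and}\qquad
   Q_{\lambda+\lambda'}=Q_\lambda Q_{\lambda'}.
\end{equation}
The first is the coherence conjecture of Pappas and Rapoport, proved by Zhu \cite{Zhu14}. The second is the factorization of Demazure modules \cite{FL,Zhu09}.

\begin{prop}\label{st:family}
For the universal $f$, there is a closed subscheme $M_f\subset\Gr_f$, flat and projective over $R_\mu$, which is stable under the positive loop group and contains the sections $\prod_j(w\varpi_j)(f_j)^{-1}$ for $w\in W$. Its geometric fibers are
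\[
   \A(\lambda_0)\times\prod_{z\neq0}\Gr_{\leq\lambda_z},
   \qquad \lambda_z:=\sum_j\ord_z(f_j)\varpi_j.
\]
\end{prop}

\begin{proof}
At the generic point of $\Spec R_\mu$, the displayed product is Galois-stable, and so defines a point of a relative Hilbert scheme. Let $S$ be the closure of this point. It is proper and birational over $\Spec R_\mu$. By flatness, the family over $S$ is stable under the group and contains the sections. Hence each geometric fiber contains the displayed product. It equals this product because, by \eqref{disp:hilb}, they have the same Hilbert polynomial. Thus $S\to\Spec R_\mu$ is quasi-finite, and it is an isomorphism since $R_\mu$ is normal.
\end{proof}

For general $f$ we define $M_f$ by base change. Over a discrete valuation ring it is the closure of its generic fiber in $\Gr_f$. For the polynomials given in the introduction, this is the definition of the local model in \cite{PZ,Le}.

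\section{Cohomology of line bundles attached to roots}\label{s:van}

We use the same symbol for a finite-dimensional $I$-module and for the associated vector bundle on $\Fl$. For $\gamma\in X^*(T)$, let $k(\gamma)$ be the one-dimensional $I$-module of weight $-\gamma$; we call $\gamma$ its \emph{label}. Its line bundle $L_\gamma$ has degrees $\langle\gamma,\alpha_i^\vee\rangle$. Characters of $G$ give trivial bundles, and we ignore them. We call $\gamma$ \emph{almost dominant} if $\langle\gamma,\alpha_i^\vee\rangle\geq-1$ for all $0\leq i\leq r$.

\subsection{The functors \texorpdfstring{$F_i$}{Fi}}
For a complex $E$ of $I$-modules, let $F_iE$ be the derived space of sections of $E$ on $P_i/I=\mathbb P^1$ which vanish at the base point. This functor commutes with tensoring by $P_i$-modules. Put $n=\langle\gamma,\alpha_i^\vee\rangle$. Then:
\begin{itemize}
\item if $n=-1$, then $F_ik(\gamma)=k(\gamma)[-1]$;
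\item if $n=0$, then $F_ik(\gamma)=0$;
\item if $n>0$, then $F_ik(\gamma)$ is a module with labels $\gamma-\alpha_i,\dotsc,\gamma-n\alpha_i$, and it has $k(s_i\gamma)$ as a submodule.
\end{itemize}
For a word $\mathbf i=(i_1,\dotsc,i_l)$, put $F_{\mathbf i}=F_{i_1}\dotsm F_{i_l}$. Then $F_{\mathbf i}E=R\Gamma(Z_{\mathbf i},E(-\partial))$, where $Z_{\mathbf i}$ is the Bott--Samelson variety and $\partial$ is its boundary divisor. If $\mathbf i$ is a reduced word for $w$, we write $F_w$, and we have $F_wE=R\Gamma(S_w,\I_w\otimes E)$.

\subsection{A base change lemma}
In this subsection we compare cohomology on $\A$ with cohomology on the generic fiber of the equicharacteristic local model. This is the scheme $M:=M_f$ over $k[[t]]$ with $f_j=(u-t)^{m_j}$. It is normal, since its generic fiber $\Gr_{\leq\mu}$ is normal and its special fiber is reduced.

\begin{lem}\label{st:basechange}
Let $\gamma$ be almost dominant, and let $\mathbf i$ be a word, possibly empty, such that $F_{\mathbf i}k(\gamma)$ is concentrated in degree $0$. Then $H^{>0}(\A,F_{\mathbf i}k(\gamma))=0$.
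\end{lem}

\begin{proof}
Trivializations of the universal torsor on the formal disc at $u=0$ form an $I$-torsor over $M$, which is trivial on the generic fiber. Let $X\to M$ be the associated bundle with fiber $Z_{\mathbf i}$, and let $\partial\subset X$ be its boundary. We pull back the $L_\lambda$ to the special fiber $X_0$ along the multiplication map $X_0\to\Fl$. Applying the equality $R\pi_{i*}\OO_Y=\OO_{\pi_i(Y)}$ repeatedly, we find that $H^{>0}(X_0,L_\lambda)=0$ for dominant $\lambda$, including $\lambda=0$. Hence each $L_\lambda$ extends uniquely to $X$. For dominant $\lambda$ its sections lift, and it is globally generated on $X$.

\emph{Step 1: $\omega_X\cong L_{-\rho}(-\partial)$.} By the formula for the canonical bundle of a Bott--Samelson tower, it suffices to treat $X=M$. The generic fiber is Gorenstein, with canonical bundle of central charge $-h^\vee$; this is due to Beilinson and Drinfeld, see \cite[\S6]{Zhu14}. Since $L_{2\rho}=\mathcal L$, the sheaf $\omega_M\otimes L_\rho$ is trivial on the generic fiber. Multiply a trivialization by a power of $t$ so that it is regular on $M$ and nonzero along some component of $\A$.

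Remove from $M$ the cells of codimension $\geq2$ in $\A$. On what remains, $\omega_M$ is invertible by \S\ref{ss:nodes}. By adjunction and \eqref{disp:omega}, the restriction of $\omega_M\otimes L_\rho$ to each component of $\A$ is trivial there. So our section is constant on each component. The components are linked by nodes, so it vanishes on none of them. The claim follows because $\omega_M$ is reflexive.

\emph{Step 2: a splitting.} For each $i$ choose a section of $L_{\omega_i}$ on $\Fl$ which does not vanish at $\tau$, and lift its pullback to a section $p_i$ on $X$. Let $\sigma\in H^0(X,\omega_X^{-1})$ be the product of $p_0\dotsm p_r$ and the canonical section of $\OO(\partial)$. Then $(t\sigma)^{p-1}$ defines a map $\varphi\colon\mathrm{Fr}_*\OO_X\to\OO_X$, with $\varphi(1)\in k[[t]]$. On the smooth locus of $X_0$ it induces the map defined by $\sigma^{p-1}$.

The part of $X_0$ above the cell $It_\nu$ is open in the Bott--Samelson variety for a reduced word of $t_\nu$ followed by $\mathbf i$. There $\sigma$ extends to an anticanonical section, whose divisor is the boundary plus a divisor missing the base point. By the criterion of Mehta and Ramanathan \cite[1.3.11]{BK}, $\varphi(1)$ is nonzero modulo $t$. So $\varphi$ is a splitting, up to a unit.

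\emph{Step 3: the cohomology is torsion-free.} Let $J$ be the set of $i$ with $\langle\gamma,\alpha_i^\vee\rangle=-1$, and let $\I$ be the ideal of $\partial+\sum_{i\in J}\operatorname{div}p_i$. Then $L_\gamma(-\partial)\cong\I\otimes L$, where $L=L_\lambda$ with $\lambda$ dominant. Let $q=p^e$. Locally a generator of $\I$ divides $\sigma$, so the map defined by $\sigma^{q-1}$ carries $\mathrm{Fr}^e_*\I$ into $\I$. Therefore the identity of $H^j(X,\I\otimes L)$ factors as
\[
   H^j(\I\otimes L)\xrightarrow{\mathrm{Fr}^e}H^j(\I\otimes L^q)
   \xrightarrow{t^{q-1}}H^j(\I\otimes L^q)\longrightarrow H^j(\I\otimes L).
\]
The first arrow sends $t$-power torsion to $t$-power torsion. Since $L$ is globally generated, $\bigoplus_{n\geq0}H^j(\I\otimes L^n)$ is a finite module over a noetherian ring, and its torsion is killed by a fixed power of $t$. Taking $q$ large, we see that $H^j(X,L_\gamma(-\partial))$ is torsion-free for every $j$.

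Hence the cohomology groups of $L_\gamma(-\partial)$ have the same dimensions on the two fibers of $X$. On the special fiber they are $H^j(\A,F_{\mathbf i}k(\gamma))$. On the generic fiber $\Gr_{\leq\mu}\times Z_{\mathbf i}$ they are obtained from $H^j(F_{\mathbf i}k(\gamma))$ by extension of scalars.
\end{proof}

\subsection{The vanishing theorem}

\begin{thm}\label{st:H2}
$H^2(\A,L_\beta)=0$ for every root $\beta$.
\end{thm}

For almost dominant $\beta$ this is contained in \eqref{st:basechange}. A root fails to be almost dominant only if it is some $-\alpha_i$, or if there are two root lengths and it is a long root pairing negatively with the coroot of a short $\alpha_i$. In this subsection we treat all such roots, except for the long roots in type $C_r$. We count $A_1$ as $C_1$, with long roots, and $B_2$ as $C_2$.

Consider a sequence of roots $\beta_0,\dotsc,\beta_l=\beta$, where $\beta_0$ is almost dominant,
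\[
   \beta_c=s_{i_c}\beta_{c-1},\qquad\text{and}\qquad\langle\beta_{c-1},\alpha_{i_c}^\vee\rangle>0.
\]
We call it \emph{good} if, for every $c$ and every $\eta$ strictly between $\beta_{c-1}$ and $\beta_c$ on their $\alpha_{i_c}$-string, $\eta$ is almost dominant and $F_{i_l}\dotsm F_{i_{c+1}}k(\eta)$ is concentrated in degree $0$. In that case $F_{i_l}\dotsm F_{i_1}k(\beta_0)$ is a module containing $k(\beta)$, and the quotient is filtered by the modules $F_{i_l}\dotsm F_{i_{c+1}}k(\eta)$. By \eqref{st:basechange}, neither the module nor the quotient has higher cohomology on $\A$. So it suffices to find a good sequence ending in $\beta$.

If $\alpha_i$ is almost dominant, then $\alpha_i,-\alpha_i$ is a good sequence. This settles the simply laced types other than $A_1$, and all short roots.

Now let $\beta$ be a long root in type $B_r$ with $r\geq3$, $F_4$ or $G_2$. In these types any $\eta$ as above is zero or a short root. It is not the negative of a short simple root: in type $G_2$ it pairs to $\pm1$ with the relevant coroot, and otherwise it is orthogonal to one short simple root, whereas no two of these are orthogonal. So $\eta$ is almost dominant, and only the condition on degrees needs checking.

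Let $W_s$ be the group generated by the short simple reflections. It has order $6$ in type $F_4$ and order $2$ otherwise. Let $\alpha$ be the unique long simple root adjacent to a short one. The $W_s$-dominant conjugate $\gamma$ of $\beta$ is either almost dominant or the negative of a long $\alpha_i$.

\emph{Case 1: $\gamma$ is almost dominant.} Descend from $\gamma$ to $\beta$ using $W_s$. There is at most one step, except in type $F_4$, where there may be two. Then the first $\eta$ pairs to $1$ with the second coroot. So the sequence is good.

\emph{Case 2: $\gamma=-\alpha_i\neq-\alpha$.} Then $\gamma$ is fixed by $W_s$ and $\alpha_i$ is almost dominant, so $\beta=\gamma$ has already been treated.

\emph{Case 3: $\gamma=-\alpha$.} The $W_s$-dominant conjugate $\beta_0$ of $\alpha$ is a positive root other than the highest root, so it is almost dominant. Descend from $\beta_0$ to $\alpha$, then to $-\alpha$, then to $\beta$. This takes place in a subsystem of type $C_2$, $C_3$ or $G_2$. In the first two cases the sequence is $2\ep_1,2\ep_2,\dotsc$, where $\ep_1,\ep_2,\dotsc$ are the weights of the standard representation in decreasing order. When we have reached $2\ep_b$, all the labels present have the form $\ep_c+\ep_b$, and these pair nonnegatively with the next coroot. In type $G_2$, with short simple root $\alpha'$, the first two $\eta$ are $\alpha+2\alpha'$ and $\alpha+\alpha'$. The next functor sends their modules to $0$ and $k(\alpha')$, and $\alpha'$ pairs positively with the last coroot. The middle step has $\eta=0$. So the sequence is good in each case.

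\subsection{Long roots in type \texorpdfstring{$C$}{C}}
In type $C_r$ no long root is almost dominant, and we argue differently. Let $\ep_1,\dotsc,\ep_{2r}$ be the weights of the standard representation $V$ in decreasing order, and extend the sequence periodically. Define $i(m)\in\{0,\dotsc,r\}$ by $\ep_m-\ep_{m+1}=\alpha_{i(m)}$. Then $\ep_m$ pairs to $1$ with $\alpha_{i(m)}^\vee$, to $-1$ with $\alpha_{i(m-1)}^\vee$, and to $0$ with the other $\alpha_j^\vee$. The neighbors of $i(m)$ in the affine Dynkin diagram are $i(m-1)$ and $i(m+1)$.

The $I$-stable lattice chain in $V((u))$ has subquotients $V[l,m]$ with labels $\ep_l,\dotsc,\ep_m$, listed from top to bottom. The module $V[l,m]$ is a $P_j$-module for $j\neq i(l-1),i(m)$. Put $E(l,m):=V[l,m]\otimes k(\ep_m)$. For $l<m$ and $j\neq i(m-1)$ we have
\begin{equation}\label{disp:rec}
   F_jE(l,m)=
   \begin{cases}
      E(l,m+1), & j=i(m),\ j\neq i(l-1),\\
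      E(l+1,m+1), & j=i(m)=i(l-1),\\
      k(\ep_l+\ep_m)[-1], & j\neq i(m),\ j=i(l-1),\\
      0, & \text{otherwise.}
   \end{cases}
\end{equation}
For the first line, replace $V[l,m]$ by the $P_j$-module $V[l,m+1]$; this is harmless because $F_jk(\ep_m+\ep_{m+1})=0$. The second line follows in the same way after removing the top piece $k(\ep_l+\ep_m)$, which $F_j$ kills. The last two lines hold because $F_j$ kills $P_j$-modules.

Fix $n$, and put $E:=E(n-1,n)$ and $i:=i(n-1)$.

\begin{lem}\label{st:typeC}
If $ws_i>w$, then $F_wE$ has no cohomology in degrees $\geq2$.
\end{lem}

\begin{proof}
Apply the letters of a reduced word for $w$ from right to left. Since $ws_i>w$, we may use \eqref{disp:rec} as long as its first two lines occur. We are done unless we meet the third line, for some $l<m$ and $j=i(l-1)\neq i(m)$. In that case
\[
   ws_i=w'v,\qquad v=s_js_{i(m-1)}s_{i(m-2)}\dotsm s_{i(n-1)},
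\]
with lengths adding, and $F_wE=F_{w'}k(\gamma)[-1]$ for $\gamma=\ep_l+\ep_m$. Put $j'=i(m-1)$. The degrees of $L_\gamma$ are nonnegative, except for a $-1$ at $j$ and, if $j'\neq i(l)$, a $-1$ at $j'$.

We claim that these exceptional indices are left descents of $v$. This is clear for $j$, and for $j'$ if $s_j$ and $s_{j'}$ commute. Suppose instead that $j$ and $j'$ are neighbors and that $j'\neq i(l)$. Then $j=i(m-2)$ and $m-2\geq l\geq n-1$, so $v$ begins with $s_js_{j'}s_j$. Each of $j$ and $j'$ has a second neighbor, namely $i(l)$ and $i(m)$. So their bond is simple, and the braid relation gives the claim.

It follows that $w'$ has no right descent at an exceptional index. Hence $L_{\gamma+\rho}$ is the pullback of an ample bundle along a birational projection from $S_{w'}$ to a Schubert variety $S$ in a partial flag variety. By \eqref{disp:omega} and Serre duality, $H^c(F_{w'}k(\gamma))$ is dual to $H^{\dim S-c}(S,L_{\gamma+\rho}^{-1})$. This vanishes for $c>0$, because $S$ is Cohen--Macaulay and Frobenius split.
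\end{proof}

Let $Y\subset\A$ be the union of the fibers of $\pi_i$ contained in $\A$. On these fibers $E$ is $\OO(-1)^{\oplus2}$, so it has no cohomology on $Y$. The ideal of $Y$ in $\A$ is filtered by sheaves $\I_{\tau w}$ with $ws_i>w$. So \eqref{st:typeC} gives $H^2(\A,E)=0$. Finally, in the exact sequence
\[
   0\to k(2\ep_n)\to E\to k(\ep_{n-1}+\ep_n)\to0
\]
the last label is almost dominant. Hence $H^2(\A,L_{2\ep_n})=0$ by \eqref{st:basechange}. This completes the proof of \eqref{st:H2}.\qed

\subsection{Embedding a deformation}
Let $\T$ be the restriction to $\A$ of the tangent sheaf of $\Fl$. It is the quotient of $L\g\otimes\OO_\A$ by the family of lattices $\mathcal B$ whose fiber at $gI$ is $\Ad(g)\bb$.

\begin{prop}\label{st:embed}
$H^1(\A,\T)=0$. The inclusion $\A\subset\Fl$ extends to a closed embedding in $\Fl_{k[\epsilon]}$ of any flat deformation of $\A$ over $k[\epsilon]$.
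\end{prop}

\begin{proof}
Choose $n,n',n''$ such that $u^{n''}\bb\subset u^{n'}\mathcal B\subset u^n\bb\subset\mathcal B$ on $\A$. Trivial bundles on $\A$ have no higher cohomology. Hence $H^1(\T)\cong H^2(\mathcal B/u^n\bb)$, and the map $H^2(\mathcal B/u^{n''}\bb)\to H^2(\mathcal B/u^n\bb)$ is an isomorphism. This map factors through $H^2(\mathcal B/u^{n'}\mathcal B)$. The bundle $\mathcal B/u^{n'}\mathcal B$ is filtered by copies of $\OO_\A$ and of the $L_\beta$, so its $H^2$ vanishes by \eqref{st:H2}.

Since $\Fl$ is formally smooth, the obstruction to extending the inclusion lies in $H^1(\A,\T)$. Any extension is a closed embedding by Nakayama's lemma.
\end{proof}

\section{Embedded deformations}\label{s:emb}

\subsection{The module \texorpdfstring{$H$}{H}}
Let $H:=\Hom(\I_\A,\OO_\A)$ be the space of first-order deformations of $\A$ inside $\Fl$. Precisely, $H$ is the union of the corresponding spaces for the finite-type closed subschemes of $\Fl$ which contain $\A$. It is a union of finite-dimensional representations of $I\rtimes\GG_m$, where $\GG_m$ acts by loop rotation. The action of $LG$ gives an equivariant map $L\g\to H$ which kills $\bb$. We use the same symbol for an element of $L\g$ and for its image.

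As $\A$ is reduced, an element $\xi\in H$ is determined by its restrictions to the open cells. These are sections of the normal bundle, whose fiber at $t_\nu$ is
\[
   N_\nu:=L\g/(\bb+\Ad(t_\nu)\bb).
\]
This is the sum of $\ttt((u))/\ttt[[u]]$ and the lines $ke_b$ with $b$ negative on both $\alc$ and $\alc+\nu$. We represent values of $\xi$ by elements of $L\g$.

\subsection{Regularity at a node}
In this subsection we find the conditions which the regularity of $\xi$ at a node imposes on its values. We keep the notation of \S\ref{ss:nodes}.

\begin{lem}\label{st:node}
Let $(a,\nu)$ be a node with $a$ small. Let $\xi\in H$, and let $g$ and $g'$ be polynomials.
\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
\item\label{it:torus}
Suppose that for some $n\geq1$ and $h,h'\in\ttt$,
\[
   \xi(U_a(x)t_\nu)=(h+g(x)e_a)u^{-n},\qquad
   \xi(U_{a'}(x)t_{\nu'})=(h'+g'(x)e_{a'})u^{-n}.
\]
Then $g(x)=g_0+g_1x$ for constants $g_0$ and $g_1$, and $h'=h+g_1\alpha^\vee$.
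\item\label{it:vertical}
If $\xi(U_a(x)t_\nu)=g(x)\Ad(U_a(x))e_{-a}u^{-m}$, then $g=0$.
\end{enumerate}
\end{lem}

\begin{proof}
\eqref{it:torus} Choose a system of positive roots containing $\alpha$, and let $K=K^-K^0K^+$ be the resulting triangular decomposition. Near $v$ we have $C\subset K^-v$ and $C'\subset K^+v$. Let $\phi$ be the projection from the completion of $\Fl$ at $v$ to $K$ and then to $K^0$. It is constant on $\A$. So $\xi(\phi)$ is a regular function on the completion of $\A$, with values in $\Lie K^0$.

At the point $U_{-a}(x^{-1})v$ of $C$, the derivative of $\phi$ along $(h+g(x)e_a)u^{-n}$ is the Cartan component of
\[
   \Ad(U_{-a}(-x^{-1}))(h+g(x)e_a)u^{-n}.
\]
A calculation in $SL_2$ shows that this component is $(h+x^{-1}g(x)\alpha^\vee)u^{-n}$. On $C'$, the vector $e_{a'}u^{-n}$ lies in $\bb$ if $n<m$, and then it may be dropped. If $n\geq m$, it lies in $\Lie K^-$. In either case $\xi(\phi)=h'u^{-n}$ on $C'$. These two functions must be regular and equal at $v$, which is the assertion.

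\eqref{it:vertical} Choose local functions $y$ and $y'$ at $v$ which vanish on $S_{t_{\nu'}}$ and $S_{t_\nu}$, respectively, and which restrict to parameters on $C$ and $C'$, respectively. Then $yy'\in\I_\A$. We have
\[
   \Ad(U_a(x))e_{-a}u^{-m}=-x^2\Ad(U_{-a}(x^{-1}))e_{-a'},
\]
and $dy'(e_{-a'})\neq0$ at $v$. Hence on $C$ the function $\xi(yy')$ is $xg(x)$ times a unit at $v$. It is regular at $x=\infty$ only if $g=0$.
\end{proof}

\subsection{Passing to a minimal parahoric}
Fix $i\in\{0,\dotsc,r\}$ and put $\A_i:=\pi_i(\A)$. The identity $s_it_\nu=t_{s_i\nu}s_i$ shows that $\A_i$ is $P_i$-stable. So its space $H_i$ of embedded first-order deformations in $LG/P_i$ is a $P_i$-module. Since $\pi_{i*}\OO_\A=\OO_{\A_i}$, evaluation on the pullbacks of the equations of $\A_i$ defines a map
\[
   r_i\colon H\to H_i,
\]
which is compatible with $I\rtimes\GG_m$ and with the maps from $L\g$.

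\begin{prop}\label{st:kernel}
The kernel of $r_i$ is spanned by $e:=e_{-a_i}$.
\end{prop}

\begin{proof}
The kernel contains $e$ because $\A_i$ is $P_i$-stable. Put $Y:=\pi_i^{-1}(\A_i)$. Its components are the $S_{t_\nu s_i}$ with $t_\nu s_i>t_\nu$, that is, with $\langle\alpha_i,\nu\rangle\leq0$. For such $\nu$, the point $\pi_i(t_\nu)$ lies in an open cell of $\A_i$. For the other $\nu$, the element $t_\nu s_i$ has length $d-1$. By \S\ref{ss:nodes}, $\pi_i(t_\nu)$ then lies in a cell of codimension one, on a single component of $\A_i$. In both cases $Y$ is smooth of dimension $d+1$ along $It_\nu$. So on each open cell, the elements of $\ker r_i$ take values in a line bundle, namely the normal bundle of $\A$ in $Y$.

Suppose that $\langle\alpha_i,\nu\rangle=-m<0$. Then this line bundle is the tangent bundle along the fibers of $\pi_i$, which is spanned at $t_\nu$ by $e_{-a_i}u^{-m}$. Apply \eqref{st:node}\eqref{it:vertical} to the node $(a_i,\nu)$. We find that every element of $\ker r_i$ vanishes at $t_\nu$. As $\ker r_i$ is $I$-stable, its elements vanish on the whole cell.

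For $\nu$ in $\Lambda:=\{\nu\in W\mu\mid\langle\alpha_i,\nu\rangle\geq0\}$, the vector $e$ is nonzero in $N_\nu$. It is fixed in $H$ by the pro-unipotent radical $I^+$ of $I$, so it trivializes the line bundle on $It_\nu$. Thus an element $\xi\in\ker r_i$ is given by functions $g_\nu$ on the cells $It_\nu$, $\nu\in\Lambda$, with $\xi=g_\nu e$.

If $\ker r_i\neq ke$, we can choose $\xi\in\ker r_i\smallsetminus ke$ which is fixed by $I^+$ modulo $ke$. Write $b\xi=\xi+c(b)e$ for $b\in I^+$. Then $c\colon I^+\to\GG_a$ is a homomorphism, and
\[
   g_\nu(bt_\nu)=g_\nu(t_\nu)-c(b).
\]

\emph{Claim: $c=0$.} By the display, $c$ vanishes on the stabilizer of $t_\nu$ for each $\nu\in\Lambda$. In particular it vanishes on $I^+\cap L^+T$. This group and the small root subgroups generate $I^+$, because every root maps $T(k[[u]])$ onto $k[[u]]^\times$. So let $a$ be small, with linear part $\alpha$. If $\alpha\neq-\alpha_i$, then $\alpha$ and $\alpha_i$ are positive on a common Weyl chamber. Hence some $\nu\in\Lambda$ has $\langle\alpha,\nu\rangle\geq0$, and $U_a$ fixes $t_\nu$. If $\alpha=-\alpha_i$, choose $\nu$ as in \eqref{st:edge}; it lies in $\Lambda$. Either $U_a$ fixes $t_\nu$, or $(a,\nu)$ is a node with $\nu'\notin\Lambda$. In the latter case $e=e_au^{-1}$ and $\xi$ vanishes on $It_{\nu'}$. So \eqref{st:node}\eqref{it:torus} shows that $g_\nu$ is constant on $U_at_\nu$. This proves the claim.

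Thus each $g_\nu$ is constant. The Weyl chambers on which $\alpha_i$ is positive are connected by galleries. So by \eqref{st:edge}, the elements of $\Lambda$ are linked by nodes $(a,\nu)$ with $\nu,\nu'\in\Lambda$ and $\alpha\neq\pm\alpha_i$. At such a node, \eqref{disp:v} shows that $a_i$ is positive on $v\alc$. Hence $e$ is a tangent vector to the slice at $v$ which is not tangent to $\A$. Choose a local equation $\phi$ of $\A$ with $e(\phi)\neq0$ at $v$. Evaluating $\xi(\phi)$ at $v$ from the two sides gives $g_\nu=g_{\nu'}$. So all the $g_\nu$ agree and $\xi\in ke$, a contradiction.
\end{proof}

\subsection{Reduction to invariant deformations}
Let $H^I$ be the space of $I$-invariants in $H$, and let $H'$ be the sum of $H^I$ and the image of $L\g$. We aim to show that $H=H'$.

Consider a $T$-invariant $\xi\in H$ which has weight $-n<0$ for loop rotation and is fixed by $I$ modulo $H'$. Then $\xi(t_\nu)=h_\nu u^{-n}$ with $h_\nu\in\ttt$. For each positive affine root $a$, comparing weights gives
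\[
   U_a(x)\xi=\xi+c_axe_au^{-n}
\]
for some $c_a\in k$. Consequently, if $\alpha$ is the linear part of $a$,
\begin{equation}\label{disp:curve}
   \xi(U_a(x)t_\nu)=\bigl(h_\nu-(\alpha(h_\nu)+c_a)xe_a\bigr)u^{-n}.
\end{equation}

\begin{lem}\label{st:equivariant}
Suppose that $c_{a_j}=0$ for $1\leq j\leq r$. Then $h_{w\nu}=wh_\nu$ for all $w\in W$, and $c_a=0$ for all small $a$.
\end{lem}

\begin{proof}
Let $a$ be small. If $(a,\nu)$ is a node, then \eqref{disp:curve} and \eqref{st:node}\eqref{it:torus} give
\[\tag{$*$}
   h_{s_\alpha\nu}=s_\alpha h_\nu-c_a\alpha^\vee.
\]
If $\langle\alpha,\nu\rangle=0$, then $U_a$ fixes $t_\nu$ and $e_au^{-n}$ is nonzero in $N_\nu$. So \eqref{disp:curve} gives $\alpha(h_\nu)+c_a=0$, and $(*)$ holds again.

For $1\leq j\leq r$ and any $\nu$, one of these two cases applies to $(a_j,\nu)$ or to $(a_j,s_j\nu)$. This proves the first assertion. For any small $a$, one of the two cases applies to some $\nu$, by \eqref{st:edge}. Then $(*)$ gives $c_a\alpha^\vee=0$.
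\end{proof}

In particular, let $\eta\in H^I$. Applying the lemma to the homogeneous components of $\eta$, we see that its values $\eta(t_\nu)\in\ttt((u))/\ttt[[u]]$ depend $W$-equivariantly on $\nu$. They determine $\eta$. If they are independent of $\nu$, then they are killed by all roots, and so $\eta$ comes from $L\z$.

\begin{thm}\label{st:embedded}
$H=H'$.
\end{thm}

\begin{proof}
Suppose not. Then there is an eigenvector $\xi\in H\smallsetminus H'$ for $T\times\GG_m$ which is fixed by $I^+$ modulo $H'$. Let $\chi$ be its $T$-weight.

An $I$-invariant vector in a $P_i$-module is $P_i$-invariant, so $r_i(H')$ is a $P_i$-submodule of $H_i$. By \eqref{st:kernel}, the image of $\xi$ in $H_i/r_i(H')$ is nonzero. It is a highest weight vector for the copy of $SL_2$ in $P_i$. Hence $\langle\chi,\alpha_i^\vee\rangle\geq0$ for all $0\leq i\leq r$. A positive linear combination of these $r+1$ coroots is zero, so $\chi$ is orthogonal to all coroots. The center of $G$ acts trivially on $H$, so $\chi=0$.

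The weights of the sections of the normal bundle of a cell $It_\nu$ are nonempty sums of negative roots, real or imaginary. So $\xi$ has weight $-n<0$ for loop rotation, and the preceding discussion applies to it. Adding $hu^{-n}$ to $\xi$, with $h\in\ttt$, changes $c_a$ by $-\alpha(h)$. Since $\alpha_1,\dotsc,\alpha_r$ are linearly independent on $\ttt$, we may assume that $c_{a_j}=0$ for $1\leq j\leq r$. By \eqref{st:equivariant}, $\xi$ is then fixed by all the small root subgroups.

Finally, let $s\in T(k[[u]])$. The element $s\xi-\xi$ of $H'$ is $T$-invariant, so it equals $h+\eta$ with $h\in\ttt((u))$ and $\eta\in H^I$. It vanishes at every $t_\nu$. Hence $\eta(t_\nu)=-h$ for all $\nu$. By the remark before the theorem, the polar part of $h$ is central and $\eta=-h$ in $H$. Thus $s\xi=\xi$. We conclude that $\xi\in H^I$, a contradiction.
\end{proof}

\section{Proof of the main results}\label{s:main}

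\subsection{Versality}

\begin{thm}\label{st:main}
For the universal $f$, the family $M_f\to\Spec R_\mu$ is a miniversal deformation of $\A$. For any complete noetherian local ring $R$ with residue field $k$, every flat proper $R$-scheme with special fiber $\A$ is isomorphic to $M_f$ for some $f$ over $R$.
\end{thm}

\begin{proof}
Let $T^1$ be the space of first-order deformations of the abstract scheme $\A$. The map $H\to T^1$ is surjective by \eqref{st:embed}, and it kills $L\g$. By \eqref{st:embedded}, we obtain a surjection $H^I/L\z\to T^1$.

This surjection is injective. Indeed, suppose that $\eta\in H^I$ is trivial as an abstract deformation. Then it comes from a global section of $\T$, which we may take to be $T$-invariant. The value of this section at each admissible $w$ lies in $\ttt((u))/\ttt[[u]]$. Suppose that $w$ and $ws_i$ are both admissible. They lie on a fiber of $\pi_i$ contained in $\A$, and the image of the section under $d\pi_i$ is constant along this fiber. So the values at $w$ and $ws_i$ agree. Every admissible element is linked to $\tau$ in this way. Hence $\eta(t_\nu)$ is independent of $\nu$, and $\eta$ comes from $L\z$.

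Next, the assignment $\eta\mapsto(\alpha_j(\eta(t_\mu)))_j$ defines a map
\[\tag{$*$}
   H^I/L\z\longrightarrow\bigoplus_{j=1}^r u^{-m_j}k[[u]]/k[[u]].
\]
The bound on the pole order holds because $U_{a_j}$ fixes both $t_\mu$ and $\eta$, while $e_{a_j}u^{-n}$ is nonzero in $N_\mu$ for $n>m_j$. The map is injective, since the values of $\eta$ are $W$-equivariant.

Now take $f_j=u^{m_j}+\epsilon g_j$ with $\deg g_j<m_j$. By \eqref{st:family}, $M_f$ is an $I$-stable deformation which contains the point
\[
   \prod_j\varpi_j(f_j)^{-1}=\Bigl(1-\epsilon\sum_jg_ju^{-m_j}\varpi_j\Bigr)t_\mu.
\]
Up to sign, its image under $(*)$ is $(g_ju^{-m_j})_j$. Therefore $(*)$ is bijective, and so is the Kodaira--Spencer map of the universal family.

Let $R'$ be a hull \cite{Sch} for the deformation functor of $\A$. It is a quotient of a power series ring $R''$ in $\dim T^1=\sum m_j$ variables over the Witt ring of $k$. The universal family is induced by a map $R'\to R_\mu$. The composite $R''\to R_\mu$ is bijective on relative cotangent spaces, and hence is an isomorphism. So $R'\cong R_\mu$.

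For the last assertion, versality gives an isomorphism of formal schemes. It is algebraic by Grothendieck's existence theorem.
\end{proof}

\subsection{Liftings over a discrete valuation ring}

\begin{cor}\label{st:dvr}
Let $O$ be a complete discrete valuation ring with uniformizer $\pi$ and residue field $k$. Let $X$ be a flat proper $O$-scheme with special fiber $\A(\mu)$.
\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
\item\label{it:smooth}
If the generic fiber of $X$ is smooth, then geometrically it is a product of flag varieties $\Gr_{\leq\lambda}$, for dominant minuscule coweights $\lambda$ with sum $\mu$. Such an $X$ exists if and only if $\mu$ is a sum of dominant minuscule coweights.
\item\label{it:regular}
If $\mu$ is minuscule, then $X$ is isomorphic to the local model $M_{u-\pi}$ if and only if $X$ is regular in codimension $2$.
\end{enumerate}
\end{cor}

\begin{proof}
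\eqref{it:smooth} By \eqref{st:main}, the possible geometric generic fibers are those listed in \eqref{st:family}. For $\lambda\neq0$, the scheme $\A(\lambda)$ is singular, and $\Gr_{\leq\lambda}$ is smooth exactly when $\lambda$ is minuscule \cite{HR20}. Both assertions follow.

\eqref{it:regular} By \eqref{st:main}, $X\cong M_{u-t}$ for some $t\in\pi O$. Rescaling $u$ shows that this scheme depends only on the valuation of $t$. So we must show that $M_{u-t}$ is regular in codimension $2$ exactly when $t$ is a uniformizer.

Let $(a,\nu)$ be a node. Here $m=1$, so $a$ is small. The scheme $M_u$ contains the closure of $U_at_\nu$ over $O$ and is stable under the Iwahori group. So it has a section through each $k$-point of the cell $Iv$. If $t\in\pi^2O$, then $M_{u-t}$ has an $O/\pi^2$-point through each of these singular points of $\A$. It is therefore not regular at any of them. As the regular locus is open, it is not regular at the generic point of $Iv$, which has codimension $2$.

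For the converse, regard $t$ as the variable in $R_\mu$. Formally at $v$, the universal family is a hypersurface
\[
   yy'=t\psi_1+p\psi_2,
\]
with $y$ and $y'$ as in the proof of \eqref{st:node}. The previous paragraph, applied to $t=0$ over the Witt ring, shows that $\psi_2(v)=0$. The Kodaira--Spencer class $\eta$ satisfies $\eta(t_\nu)=\pm\nu u^{-1}$. By \eqref{disp:curve}, its value along $C$ is $\pm(\nu u^{-1}+xe_{-a'})$. Hence $\psi_1(v)=\pm\eta(yy')(v)$ is nonzero, and $M_{u-\pi}$ is regular at $v$. This holds for every node. Since the generic fiber and the open cells are smooth, $M_{u-\pi}$ is regular in codimension $2$.
\end{proof}

\begin{thebibliography}{LRVW}

\bibitem[AGLR]{AGLR} J. Ansch\"utz, I. Gleason, J. Louren\c co, and T. Richarz, \emph{On the $p$-adic theory of local models}, arXiv:2201.01234.

\bibitem[BK]{BK} M. Brion and S. Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Progr. Math. 231, Birkh\"auser, 2005.

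\bibitem[CS]{CS} D. Cartwright and B. Sturmfels, \emph{The Hilbert scheme of the diagonal in a product of projective spaces}, arXiv:0901.0212.

\bibitem[DFF]{DFF} I. Dumanski, E. Feigin, and M. Finkelberg, \emph{Beilinson--Drinfeld Schubert varieties and global Demazure modules}, arXiv:2003.12930.

\bibitem[FHLR]{FHLR} N. Fakhruddin, T. Haines, J. Louren\c co, and T. Richarz, \emph{Singularities of local models}, arXiv:2208.12072.

\bibitem[Fa]{Fa} G. Faltings, \emph{Algebraic loop groups and moduli spaces of bundles}, J. Eur. Math. Soc. 5 (2003), 41--68.

\bibitem[FL]{FL} G. Fourier and P. Littelmann, \emph{Tensor product structure of affine Demazure modules and limit constructions}, Nagoya Math. J. 182 (2006), 171--198.

\bibitem[GL]{GL} I. Gleason and J. Louren\c co, \emph{Tubular neighborhoods of local models}, arXiv:2204.05526.

\bibitem[HR20]{HR20} T. Haines and T. Richarz, \emph{Smoothness of Schubert varieties in twisted affine Grassmannians}, Duke Math. J. 169 (2020), 3223--3260.

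\bibitem[HR22]{HR22} T. Haines and T. Richarz, \emph{Normality and Cohen--Macaulayness of parahoric local models}, arXiv:1903.10585.

\bibitem[HPR]{HPR} X. He, G. Pappas, and M. Rapoport, \emph{Good and semi-stable reductions of Shimura varieties}, arXiv:1804.09615.

\bibitem[Ka]{Ka} S. S. Kannan, \emph{On the automorphism group of a smooth Schubert variety}, Algebr. Represent. Theory 19 (2016), 761--782.

\bibitem[KS]{KS} S. Kumar and K. Schwede, \emph{Richardson varieties have Kawamata log terminal singularities}, Int. Math. Res. Not. (2014), 842--864.

\bibitem[Le]{Le} B. Levin, \emph{Local models for Weil-restricted groups}, Compos. Math. 152 (2016), 2563--2601.

\bibitem[LRVW]{LRVW} J. Louren\c co, T. Richarz, E. Viehmann, and T. Wedhorn, \emph{Moduli descriptions of $v$-sheaf local models}, arXiv:2610.17878.

\bibitem[Ma]{Ma} O. Mathieu, \emph{Formules de caract\`eres pour les alg\`ebres de Kac--Moody g\'en\'erales}, Ast\'erisque 159--160 (1988).

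\bibitem[PR]{PR} G. Pappas and M. Rapoport, \emph{Twisted loop groups and their affine flag varieties}, Adv. Math. 219 (2008), 118--198.

\bibitem[PZ]{PZ} G. Pappas and X. Zhu, \emph{Local models of Shimura varieties and a conjecture of Kottwitz}, Invent. Math. 194 (2013), 147--254.

\bibitem[RZ]{RZ} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, Princeton Univ. Press, 1996.

\bibitem[Sch]{Sch} M. Schlessinger, \emph{Functors of Artin rings}, Trans. Amer. Math. Soc. 130 (1968), 208--222.

\bibitem[Sl]{Sl} P. Slodowy, \emph{Simple singularities and simple algebraic groups}, Lecture Notes in Math. 815, Springer, 1980.

\bibitem[Sm]{Sm} B. Smithling, \emph{Topological flatness of orthogonal local models in the split, even case. I}, Math. Ann. 350 (2011), 381--416.

\bibitem[YZZ]{YZZ} J. Yang, I. Zachos, and Z. Zhao, \emph{On $p$-adic integral moduli schemes and local models for PEL type D}, arXiv:2602.23813.

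\bibitem[Z09]{Zhu09} X. Zhu, \emph{Affine Demazure modules and $T$-fixed point subschemes in the affine Grassmannian}, Adv. Math. 221 (2009), 570--600.

\bibitem[Z14]{Zhu14} X. Zhu, \emph{On the coherence conjecture of Pappas and Rapoport}, Ann. of Math. 180 (2014), 1--85.

\end{thebibliography}

\end{document}
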